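\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{keylemma}{Lemma \ref{key}}
\newtheorem*{maintheorem}{Theorem \ref{lr}}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Incidence graphs and Schubert times Schur]{Incidence graphs and a Littlewood-Richardson rule for Schubert times Schur polynomials.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By means of local moves on planar graphs of points and lines, we give a positive rule for multiplying an arbitrary Schubert polynomial by any Schur polynomial whose shape does not contain the staircase $(4,3,2,1)$. This settles the case of three rows, and the case of all Schur polynomials in at most four variables.
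\end{abstract}

\maketitle

\section{Introduction}

Schubert polynomials $\Sch_w$ were defined by Lascoux and Sch\"utzenberger \cite{ls} to represent the Schubert classes of the flag manifold. Kogan \cite{ko} used an insertion algorithm for rc-graphs to multiply $\Sch_w$ by a Schur polynomial in $n$ variables, under the hypothesis that $w$ has no descent after position $n$. We remove the hypothesis on $w$ for a large family of Schur polynomials.

Fix $n\geq 1$. For a permutation $w$ and a partition $\mu$ write
\begin{equation}\label{def}
\Sch_w\, s_\mu(x_1,\dots,x_n)=\sum_u c^u_{w,\mu}\,\Sch_u .
\end{equation}
The coefficients are nonnegative for geometric reasons, and vanish unless $|\mu|=\ell(u)-\ell(w)$. The problem is to find combinatorial objects which they count.

Earlier rules restrict either the permutations or the shape. Kogan's case was treated again in \cite{ky} and \cite{le}, and was extended to permutations with separated descents by Huang \cite{hu}; see also \cite{sa}. The puzzles of Knutson and Zinn-Justin \cite{kz} allow $w$ to have one descent after position $n$. For arbitrary $w$, Sottile \cite{so} gave a rule for hooks (see also \cite{ko2}), M\'esz\'aros, Panova and Postnikov \cite{mpp} handled a hook with one added box, and Yu \cite{yu} recently solved the case of two rows, hence of two columns.

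Our rule applies to every $w$ and every $n$, provided that
\begin{equation}\label{shape}
\mu_4=0,\quad\text{or}\quad\mu_3\leq1,\quad\text{or}\quad\mu_2\leq 2,\quad\text{or}\quad\mu_1\leq3,
\end{equation}
that is, provided that $\mu$ does not contain $(4,3,2,1)$. These shapes include all those just listed, all shapes with three rows or three columns, and all shapes with at most nine boxes. The smallest ones outside the earlier families are $(3,3,1)$ and $(3,2,2)$.

To a pair $(w,u)$ we attach planar graphs whose vertices stand for points and lines of the projective plane. In Section 3 we describe local moves, each of which replaces such a graph by at most two simpler ones. Repeating them produces a tree, and the objects we count, called reductions, are built from its branches. Each move expresses an elementary identity with positive coefficients. The main difficulty is to show that the process never gets stuck, and this is done in the following lemma for a class of graphs which we call admissible.

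\begin{keylemma}
Some move applies to every admissible graph which is not terminal, and all the resulting graphs are admissible. Every sequence of moves is finite.
\end{keylemma}

From this lemma we obtain the main result.

\begin{maintheorem}
Let $w$ and $u$ be any permutations, and let $\mu$ be a partition of $\ell(u)-\ell(w)$ which does not contain $(4,3,2,1)$. Then $c^u_{w,\mu}$ is the number of reductions of $(w,u)$ of shape $\mu$.
\end{maintheorem}

\begin{remark}{\rm
For $n\leq4$ the theorem yields a rule with no restriction on $w$ or $\mu$ (Corollary \ref{four}). For larger $n$ we do not solve the general problem: the method is tied to the projective plane, and the remaining shapes still need a hypothesis on $w$. Proposition \ref{tail}, a simple consequence of \cite{kz}, weakens that hypothesis to one which permits any number of descents after position $n$.}
\end{remark}

Several ideas are borrowed. Like Yu \cite{yu}, we specialize the skew Schubert functions of Bergeron and Sottile \cite{bs2} to a few variables and study them through positroid varieties \cite{kls}. Our first graph is a projection of a vector-relation configuration \cite{agpr}. The second was suggested by momentum polygons and BCFW shifts \cite{ab} and by T-graphs \cite{ks}. Move 2 and the use of Euler's formula are modeled on Kuperberg's $SL_3$ webs \cite{ku} and their configuration spaces \cite{fkk}, while Moves 3--5 imitate Vakil's degenerations \cite{va}.

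Section 2 encodes pairs of permutations by diagrams and introduces incidence graphs. Section 3 contains the moves and the proof of Lemma \ref{key}. In Section 4 we state the rule and derive it from three further lemmas, which are proved in Section 5.

\section{Diagrams and Incidence Graphs.}

This section has two parts. We first express the numbers $c^u_{w,\mu}$ through a Young diagram with dots, and then study configurations of points and lines.

Choose $N>n$ with $w,u\in S_N$ and put $k=N-n$. Let $\sigma_i$ be the transposition of $i$ and $i+1$. Suppose that $i\neq n$ and $u(i)>u(i+1)$. The divided difference $\partial_i$ commutes with multiplication by $s_\mu(x_1,\dots,x_n)$, so applying it to (\ref{def}) gives
\begin{equation}\label{cycle}
c^u_{w,\mu}=\begin{cases}c^{u\sigma_i}_{w\sigma_i,\mu}&\text{if } w(i)>w(i+1),\\ 0&\text{otherwise.}\end{cases}
\end{equation}
This is a case of Knutson's descent cycling \cite{kn}. Next, put $\bar w=w_0ww_0$, where $w_0$ is the longest element of $S_N$. The automorphism $x_i\mapsto-x_{N+1-i}$ of the cohomology of the flag manifold sends $\Sch_w$ to $\Sch_{\bar w}$, and $s_\mu(x_1,\dots,x_n)$ to $s_{\mu'}(x_1,\dots,x_k)$, where $\mu'$ is the conjugate partition. So the coefficient is unchanged by the substitution
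\begin{equation}\label{dual}
(w,u,\mu,n)\longmapsto(\bar w,\bar u,\mu',k).
\end{equation}

Consider a Young diagram inside the $n\times k$ rectangle, with dots in some of its boxes. We always read the boxes row by row from the top, and each row from left to right. The $N$ rows and columns of the rectangle are called {\it wires}. At the start, positions $1,\dots,N$ are held by rows $n,\dots,1$ and columns $1,\dots,k$. When we come to the box in row $a$ and column $b$, these two wires hold positions $i$ and $i+1$, where $i=n-a+b$ is the {\it index} of the box. They then trade positions. A wire is {\it fresh} as long as none of its dots has been read. We call the filling a {\it diagram} if at every empty box the row or the column is fresh. These are Postnikov's Le-diagrams \cite{po}.

Let $D$ be a diagram with $d$ dots, and give each dot a parameter $\theta\in\C$. Assign arbitrary numbers to the rows and zero to the columns. At each dot, replace the numbers $r$ and $c$ of its row and column by
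\begin{equation}\label{step}
r'=c+\theta r,\qquad c'=r.
\end{equation}
For fixed parameters, the vectors obtained at the end form an $n$-dimensional subspace $V\subset\C^N$. Choose a projective variety $X$, birational to the parameter space $\C^d$, on which $V$ extends to a subbundle of $X\times\C^N$. Let $x_1,\dots,x_n$ be the Chern roots of $V^*$, and define the symmetric function
\begin{equation}\label{F}
F_D(y)=\int_X\prod_{i,j}\frac1{1-x_iy_j}=\sum_{|\mu|=d}s_\mu(y)\int_Xs_\mu(x_1,\dots,x_n).
\end{equation}
It does not depend on $X$, by the projection formula.

Regard each dot as an edge joining two wires. The rows and columns of a connected component with at least one dot form a smaller diagram, called a {\it component} of $D$. By (\ref{step}), $V$ is the direct sum of a constant space and the spaces of the components, and these depend on disjoint sets of parameters. Hence, as in \cite{bs1},
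\begin{equation}\label{product}
F_D=F_{D_1}\cdots F_{D_s},\qquad\text{where $D_1,\dots,D_s$ are the components of $D$.}
\end{equation}

The diagram of a pair $(w,u)$ is found as follows. Use (\ref{cycle}) until $u$ has no descent other than $n$, and take the Young diagram with rows $u(n)-n,\dots,u(1)-1$. Read its boxes. At a box of index $i$, if $w(i)>w(i+1)$, replace $w$ by $w\sigma_i$ and leave the box empty. Otherwise put a dot in it. If the second case of (\ref{cycle}) occurs, or if $w$ is not the identity at the end, we say that the pair has no diagram.

\begin{lemma}\label{diagram}
If $(w,u)$ has no diagram, all $c^u_{w,\mu}$ vanish. Otherwise the above filling is a diagram $D$ with $\ell(u)-\ell(w)$ dots, and $F_D=\sum_\mu c^u_{w,\mu}s_\mu$.
\end{lemma}

\begin{proof}
Let each wire carry the entry of the current permutation in its position. The two wires keep their entries at an empty box and exchange them at a dot. In both cases the row leaves with the larger one. So the entry of a row never decreases, and that of a column never increases. Suppose the box $(a,b)$ has nearest dots $(a,b')$ to its left and $(a',b)$ above it. Then row $a$ arrives with the entry which column $b'$ brought to $(a,b')$, and column $b$ arrives with the entry which row $a'$ brought to $(a',b)$. The first is smaller, because row $a'$ and column $b'$ had already met at $(a',b')$. So $(a,b)$ receives a dot, and the filling is a diagram.

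By (\ref{cycle}) we may assume that $u$ has no descent other than $n$. If $i_1,\dots,i_m$ are the indices of the boxes, then $\sigma_{i_m}\cdots\sigma_{i_1}$ is a reduced word for $u$. We use the following results of Deodhar and of Marsh and Rietsch \cite[Sections 3--5]{mr}. The procedure ends at the identity exactly when $w\leq u$ in Bruhat order, and the empty boxes then form the positive distinguished subexpression for $w$. Moreover, let $g_j$ be the permutation matrix of $\sigma_{i_j}$ for an empty box, and $1+\theta_jE_{i_j+1,i_j}$ for a dot. Then $\theta\mapsto g_m\cdots g_1B$ is a birational map onto the Richardson variety $X=\overline{B_-wB/B}\cap\overline{BuB/B}$. (The signs in the permutation matrices of \cite{mr} can be absorbed into the parameters and into $B$.)

With coordinates listed by position, the first $n$ columns of $g_m\cdots g_1$ span $V$. Finally, $c^u_{w,\mu}$ is the integral of $s_\mu(x_1,\dots,x_n)$ over $X$, and is zero unless $w\leq u$; see \cite[Chapter 10]{fu}.
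\end{proof}

An {\it incidence graph} $\Gamma$ is a finite bipartite graph, possibly with multiple edges, whose two kinds of vertices are called {\it points} and {\it lines}. We write $v$ and $e$ for its numbers of vertices and edges. A {\it configuration} assigns points and lines of $\PP^2$ to the vertices so that adjacent vertices are incident. It is {\it faithful} if distinct vertices have distinct images and there are no other incidences.

Configurations form a nonempty projective scheme $Z(\Gamma)$, cut out by one equation for each edge. So every component of $Z(\Gamma)$ has dimension at least $2v-e$. We call $\Gamma$ {\it tight} if $\dim Z(\Gamma)=2v-e$. A tight graph has no multiple edges, since erasing a repeated edge raises the lower bound without changing $Z(\Gamma)$.

An {\it ear} is a path $L_0,p,L,p_0$ added to a graph, where the point $p$ and the line $L$ are new, while $L_0$ and $p_0$ are old and not adjacent. A graph is {\it constructible} if it can be built from the empty graph by adding ears and vertices of degree at most one. Deleting vertices preserves this property, because a proper part of an ear can be added one vertex at a time.

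\begin{lemma}\label{constr}
If $\Gamma$ is constructible, then it is tight, $Z(\Gamma)$ is irreducible and generically reduced, and a general configuration is faithful.
\end{lemma}

\begin{proof}
We use induction. Adding a vertex of degree at most one gives a bundle with fiber $\PP^2$ or $\PP^1$. For an ear, the fiber of the map which forgets $p$ and $L$ is a $\PP^1$, cut out transversally, where $p_0\notin L_0$. It is a union of two copies of $\PP^1$ where $p_0\in L_0$. By faithfulness the second case occurs over a proper closed subset, whose preimage has dimension less than $2v-e$ and so contains no component. This proves everything except faithfulness.

In each case a new point is either general in the plane or general on an old line. As the old lines are distinct, it avoids the old points and all other old lines. The dual statement holds for a new line.
\end{proof}

\section{Reduction Algorithm}

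The algorithm has two versions, one for each of the first two cases of (\ref{shape}).

A {\it marked graph} is an incidence graph in which every vertex $A$ carries some number $m_A\geq0$ of marks. Let $\Gamma^+$ be obtained by adding a vertex $\infty$, joined by one edge to each marked vertex. We call $\Gamma$ {\it admissible} if it is tight and $\Gamma^+$ is planar. Tightness will be used only in proofs, and never has to be tested.

Before each move, choose a drawing of $\Gamma^+$ on the sphere. Two distinct marked vertices are {\it consecutive} if their edges are next to each other around $\infty$. A {\it square} is a $4$-cycle of $\Gamma$ which bounds a face. When two vertices are merged, the new vertex inherits all their marks and edges. The graphs produced by a move are called children.

\begin{itemize}
\item[1.] Take an unmarked vertex of degree at most two. If its degree is two, delete it. Otherwise discard the graph.
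\item[2.] Take a square $p,L,q,M$. In one child merge the points $p$ and $q$, and in the other merge the lines $L$ and $M$. In each child the edges of the square become two double edges, which we replace by single edges.
\item[3.] Take a point $p$ and a line $L$ which are consecutive and not adjacent. In one child remove a mark from both. In the other remove a mark from $L$ and add the edge $pL$.
\item[4.] Take two consecutive lines. Remove a mark from both, and join them to a new point with one mark.
\item[5.] Take two marked points $p,q$ adjacent to a line $L$, where $\deg L=2$ or $\deg p=1$. Alternatively, take consecutive points $p,q$ with no common neighbor, and first join them to a new unmarked line $L$. In one child remove a mark from both $p$ and $q$ and add a mark to $L$. In the other merge $p$ and $q$, replace the double edge to $L$ by a single edge, and transfer one mark from the merged point to $L$.
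\end{itemize}

Move 1 is used whenever possible, and Move 2 has priority over Moves 3--5. We stop at the following {\it terminal} graphs, to which we give {\it weights}. Here $a,b\geq1$.
$$
\begin{array}{l|l}
\text{the empty graph}&(0,0)\\
\text{one point with $a$ marks}&(a-1,0)\\
\text{one line with $b$ marks}&(0,b-2),\ \text{discarded if } b=1\\
\text{a point with $a$ marks joined to a line with $b$ marks}&(a-1,b-1)
\end{array}
$$

An {\it anchored graph} is a marked graph with a distinguished point $O$, in which every marked vertex is a line adjacent to $O$. It is {\it admissible} if it is planar and $\Gamma-O$ is tight, so multiple edges at $O$ are allowed. It is {\it terminal} if it consists of $O$ alone. For anchored graphs we draw $\Gamma$ itself on the sphere, and use the first possible move from the following list.

\begin{itemize}
\item[$1^*$.] Apply Move 1 to a vertex other than $O$.
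\item[$2^*$.] Take a line joined to $O$ by several edges, and erase one of them. In one child add a mark to the line. In the other do not; we call this a {\it free erasure}.
\item[$3^*$.] Take a line of degree one with $m\geq1$ marks. Delete it and {\it record} the number $m-1$.
\item[$4^*$.] Apply Move 2, to a square which avoids $O$ if there is one.
\end{itemize}

In either version, choosing one move for each graph that appears produces a {\it reduction tree}. A {\it branch} is a path from its root to a terminal graph which is not discarded.

We need some consequences of Euler's formula. A simple planar bipartite graph with no $4$-cycle is a forest or has all faces of length at least six. Therefore it satisfies
\begin{equation}\label{euler}
2e\leq3v-6\ \text{ if } v\geq4,\qquad\text{and}\qquad 2e<3v-3\ \text{ if } v\geq 2.
\end{equation}
Part (a) of the next lemma is a form of Greendlinger's lemma from small cancellation theory.

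\begin{lemma}\label{planar}
Let $\Gamma$ be a simple incidence graph drawn on the sphere.

{\rm(a)} If $\Gamma$ has no $4$-cycle and all its vertices of degree at most two lie on one face, then $\Gamma$ is constructible.

{\rm(b)} Let $\Delta$ be an open disc bounded by a $4$-cycle $C$, and let $O$ be a vertex not in $\Delta$. Suppose that each vertex in $\Delta$ has degree at least three, or has degree two and is adjacent to $O$. Then some $4$-cycle bounds a face contained in $\Delta$.
\end{lemma}

\begin{proof}
(a) We claim that a nonempty $\Gamma$ has a vertex of degree at most one, or two adjacent vertices of degree two. If not, pass to a connected component, and let it have $b$ vertices of degree two. The distinguished face has length at least $2b$, and each of the other $e-v+1$ faces has length at least six. So $2e\geq2b+6(e-v+1)$, that is, $2e\leq3v-b-3$. But the sum of the degrees is at least $3v-b$, which proves the claim.

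Two adjacent vertices of degree two belong to an ear, as there is no $4$-cycle. Delete the vertex or the pair just found. Their neighbors now lie on the distinguished face, so induction applies.

(b) Let $H$ be the part of $\Gamma$ in the closure of $\Delta$. A second $4$-cycle in $H$ would bound a smaller disc with fewer vertices, so we may assume there is none. Suppose that $\Delta$ contains $i\geq1$ vertices. Let $S$ be the sum of their degrees, and let $e_O\leq e_C$ be the numbers of edges from them to $O$ and to $C$. By hypothesis $S+e_O\geq3i$.

The degree sum of $H$ is $8+S+e_C$. Applying (\ref{euler}) to $H$ with one edge of $C$ erased, we get $S+e_C\leq3i$. Hence $e_C=e_O$. So $O$ and the $i$ vertices span a graph with no $4$-cycle and with degree sum $S+e_O\geq 3i$, contrary to (\ref{euler}). Thus $i=0$ and $\Delta$ is a face.
\end{proof}

\begin{lemma}\label{key}
Some move applies to every admissible graph which is not terminal, and all the resulting graphs are admissible. Every sequence of moves is finite.
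\end{lemma}

\begin{proof}
{\it Marked graphs.} If $\deg A\leq2$, the map $Z(\Gamma)\to Z(\Gamma-A)$ is onto, with fibers of dimension at least $2-\deg A$. So deleting $A$ preserves tightness, and Move 1 preserves admissibility. Move 2 preserves planarity, because we merge across a face. It preserves tightness, because $2v-e$ is unchanged and the configurations of a child form a subset of $Z(\Gamma)$.

Assume from now on that Moves 1 and 2 do not apply. Then $\Gamma$ has no $4$-cycle. Indeed, the vertices on the side of such a cycle away from $\infty$ would be unmarked, hence of degree at least three, and Lemma \ref{planar}(b) would give a square. Vertices of degree at most two are marked, so they lie on the face of $\Gamma$ containing $\infty$. By Lemma \ref{planar}(a), $\Gamma$ is constructible. This remains true after the preliminary step of Move 5: the new line can be drawn next to $\infty$ and joined to it, and it creates no $4$-cycle.

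By Lemma \ref{constr}, each of the conditions $p\in L$ in Move 3, equality of the two lines in Move 4, and $p=q$ in Move 5 defines a subset of $Z(\Gamma)$ of dimension less than $2v-e$. In the second children of Moves 3 and 5 the number $2v-e$ drops by one, so they are tight. The first children differ from $\Gamma$ only in their marks. In Move 4 the number $2v-e$ is unchanged. The new point is determined when the two lines differ, and has one degree of freedom when they coincide. So this child is tight as well.

For planarity in Moves 3 and 4, draw the new edges along the two consecutive edges at $\infty$. In Move 5 the line $L$ can be joined to $\infty$. If $\deg L=2$, it is already marked or was just added, and if $\deg p=1$ we follow the path $L,p,\infty$. This settles the first child. For the second, if $\deg p=1$ we also delete $p$. If $\deg L=2$ we contract the edges $pL$ and $qL$, and redraw $L$ beside the edge from the merged point to $\infty$.

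Now suppose that no move applies. Then every vertex consecutive to a marked line is adjacent to it, and any two consecutive points have a common neighbor. Consider first the case where at most one vertex is marked, or exactly two are marked and they are adjacent. Then $2e\geq3v-4$, so $v\leq3$ by (\ref{euler}). All degrees are then at most two, so all vertices are marked and $\Gamma$ is terminal.

We show that no other case occurs. Being constructible, $\Gamma$ has a line of degree at most two or a point of degree at most one, and this vertex is marked. Suppose it is a line $L$. The vertices consecutive to $L$ are adjacent to it, and there are two of them, since otherwise we are in the first case. So Move 5 applies. Suppose it is a point $p$. Some vertex is consecutive to $p$, so $p$ has a neighbor $L$, and every vertex consecutive to $p$ is $L$ or a point adjacent to $L$. Since we are not in the first case, one of them is a point, and again Move 5 applies.

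Finally, if there are $a$ marks on points and $b$ marks on lines, every move decreases $v+6a+4b$.

{\it Anchored graphs.} Every move decreases the number of edges, preserves planarity, and leaves marked lines adjacent to $O$. The arguments given for Moves 1 and 2 show that $\Gamma-O$ stays tight under Moves $1^*$--$3^*$, and under Move $4^*$ for a square which avoids $O$.

Assume that none of these applies and that $\Gamma$ is not terminal. Then $\Gamma$ is simple, and every vertex other than $O$ has degree at least three, or has degree two and is adjacent to $O$. Hence $2e\geq3(v-1)$, and $\Gamma$ has a $4$-cycle by (\ref{euler}). By Lemma \ref{planar}(b) it has a square, which must have the form $O,L,p,M$. So Move $4^*$ applies.

The same lemma, applied to the side of a cycle away from $O$, shows that $\Gamma-O$ has no $4$-cycle. The vertices of degree at most two in $\Gamma-O$ are neighbors of $O$, so $\Gamma-O$ is constructible by Lemma \ref{planar}(a). Merging $p$ with $O$ deletes $p$ from $\Gamma-O$, which therefore stays constructible, hence tight. Merging $L$ with $M$ removes one vertex and one edge from $\Gamma-O$, and cuts out a proper closed subset of the irreducible variety $Z(\Gamma-O)$. So both children are admissible.
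\end{proof}

\section{Littlewood-Richardson rule for shapes not containing $(4,3,2,1)$.}

We now attach graphs to diagrams. In both constructions the boxes are read in the usual order, and the graph changes only at the dots.

{\it The marked graph $\Gamma(D)$.} Start with one isolated point for each row, and let the row {\it sit} at this point. At a dot, suppose its row sits at $p$.
\begin{itemize}
\item If the column is fresh, let it sit at $p$ too.
\item Otherwise the column sits at some point $q$. Let $L$ be the line adjacent to $p$ and $q$, creating one if there is none. Attach a new point $p'$ to $L$. Move the column to $p$ and the row to $p'$.
\end{itemize}
At the end, give each point one mark for every wire which sits there.

{\it The anchored graph $\Gamma^*(D)$.} Here $D$ is assumed to be connected, meaning that its dots connect all its wires, and to have at least two rows. Start with a single point $o$. We maintain a closed walk from $o$, called the {\it polygon}. It has one {\it side}, a path of the form point, line, point, for each wire which is not fresh. The sides come in the order of the positions of their wires, an order which empty boxes do not change. Let $p_j$ be the point reached after the sides in positions at most $j$. The points $p_j$ are the {\it corners}.

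At a dot of index $i$, put $p=p_{i-1}$ and $q=p_{i+1}$. Let $L$ be the line of the side of the row; if the row is fresh, let $L$ be a new line attached to $p$. Attach a new point $p'$ to $L$. If $q$ is adjacent to $L$, put $M=L$, and otherwise join $p'$ and $q$ to a new line $M$. The side of the column becomes $(p,L,p')$, and that of the row becomes $(p',M,q)$.

At the end, merge all corners of the final polygon into one point $O$. For each side, erase one edge between its line and $O$, and put one mark on that line.

These graphs are admissible, by Lemmas \ref{three} and \ref{hook} below. Let $D$ be the diagram of $(w,u)$, and fix any reduction trees for the graphs of $D$ and of its components. We define a {\it reduction of $(w,u)$ of shape $\mu$}, for a partition $\mu$ of $\ell(u)-\ell(w)$, as follows. If the pair has no diagram, there are no reductions.

\begin{itemize}
\item[(i)] If $\mu_4=0$, a reduction is a branch of the tree of $\Gamma(D)$ whose terminal graph has weight $(\mu_1-\mu_2,\mu_2-\mu_3)$.

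\item[(ii)] Let $\mu_3\leq1$, and let the component $D_i$ have $n_i$ rows and $k_i$ columns. If $n_i=1$, put $\lambda^i=(k_i)$. If $n_i\geq2$, choose a partition $\lambda^i=(\lambda_1,\lambda_2,1^b)$ with $\lambda_2\geq1$, a branch of the tree of $\Gamma^*(D_i)$ with $n_i-2-b$ free erasures, and a semistandard tableau of shape $(k_i-\lambda_2,k_i-\lambda_1)$ whose content is the sequence recorded along the branch. A reduction consists of these choices and a Littlewood-Richardson tableau of content $\mu$ on the skew shape made of $\lambda^1,\dots,\lambda^s$ placed corner to corner.

\item[(iii)] If $\mu_1\leq3$ or $\mu_2\leq2$, make the substitution (\ref{dual}) and use (i) or (ii).
\end{itemize}
When several cases apply, any one of them may be used.

\begin{theorem}\label{lr}
Let $w$ and $u$ be any permutations, and let $\mu$ be a partition of $\ell(u)-\ell(w)$ which does not contain $(4,3,2,1)$. Then $c^u_{w,\mu}$ is the number of reductions of $(w,u)$ of shape $\mu$.
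\end{theorem}

For a small example in which (i) and (ii) can be compared, take $n=3$, $w=214365$ and $u=456123$. The diagram is
$$
D=\begin{array}{|c|c|c|}\hline &\bullet& \\ \hline \bullet&\bullet&\bullet\\ \hline &\bullet&\bullet\\ \hline\end{array}\ .
$$
The graph $\Gamma(D)$ is a $6$-cycle with one more point attached to each line, and each of its six points has one mark. Moves 5 and 1 turn it into a $6$-cycle with one mark on every vertex. Apply Move 5 again. The first child leads to one branch, of weight $(0,0)$. The second has a square. Merging its points leads to the weight $(1,1)$, and merging its lines leads to the weights $(1,1)$ and $(0,3)$. So $F_D=s_{222}+2s_{321}+s_{33}$.

The graph $\Gamma^*(D)$ has six lines, each with one mark and one edge to $O$, and one further point adjacent to three of them. Its tree has three branches. One has a free erasure and records only zeros, which gives $s_{33}$. Each of the other two has no free erasure and records a single $1$ among zeros, which gives $2s_{321}$.

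The proof of the theorem rests on three lemmas about a generating function. Let $t_0,t_1,t_2$ be variables, and put $y_c=1/t_c$, $\tau=-t_0$ and $z=1/\tau$. Give each vertex $A$ a variable $\xi_A$, and define
$$
\int_Af=\sum_{c=0}^2\frac{f|_{\xi_A=t_c}}{\prod_{c'\neq c}(t_c-t_{c'})},\qquad
\langle\Gamma\rangle=\int\prod_{\text{edges } pL}(\xi_L-\xi_p)\prod_p\xi_p^{-m_p}\prod_L\xi_L^{m_L},
$$
where the last integral is taken over all vertices. For an anchored graph, define $\langle\Gamma\rangle^*$ in the same way, but set $\xi_O=t_0$ instead of integrating over $O$.

\begin{lemma}\label{values}
If $\Gamma$ is an admissible marked graph and $t_0t_1t_2=1$, then
$$
\langle\Gamma\rangle=\sum_{\rm branches}s_{(a+b,b)}(y_0,y_1,y_2),
$$
where $(a,b)$ is the weight of the branch. If $\Gamma$ is an admissible anchored graph, then
$$
\langle\Gamma\rangle^*=\sum_{\rm branches}\tau^j\prod_ih_{\alpha_i}(t_1,t_2),
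$$
where the branch has $j$ free erasures and records $\alpha_1,\alpha_2,\dots$.
\end{lemma}

\begin{lemma}\label{three}
For a diagram $D$ with $n$ rows, $\Gamma(D)$ is admissible and
$$
\langle\Gamma(D)\rangle=(y_0y_1y_2)^nF_D(y_0,y_1,y_2).
$$
\end{lemma}

For the third lemma, let $f\mapsto f(y_1,y_2|z)$ be the specialization of symmetric functions given by
$$
\prod_i\frac{1+x_iz}{(1-x_iy_1)(1-x_iy_2)}=\sum_\lambda s_\lambda(x)\,s_\lambda(y_1,y_2|z).
$$
By Berele and Regev \cite{br}, $s_\lambda(y_1,y_2|z)=0$ if $\lambda_3\geq2$, while for $\lambda_2\geq1$
\begin{equation}\label{BR}
s_{(\lambda_1,\lambda_2,1^b)}(y_1,y_2|z)=(y_1+z)(y_2+z)\,z^b\,s_{(\lambda_1-1,\lambda_2-1)}(y_1,y_2).
\end{equation}

\begin{lemma}\label{hook}
For a connected diagram $D$ with $n\geq2$ rows and $k$ columns, $\Gamma^*(D)$ is an admissible anchored graph and
$$
F_D(y_1,y_2|z)=(y_1+z)(y_2+z)\,(y_1y_2)^{k-1}z^{n-2}\,\langle\Gamma^*(D)\rangle^*.
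$$
\end{lemma}

These lemmas are proved in Section 5. We first deduce the theorem from them.

By Lemma \ref{diagram} we have to find the coefficient of $s_\mu$ in $F_D$. On $y_0y_1y_2=1$ a Schur polynomial $s_\mu(y_0,y_1,y_2)$ with $\mu_4=0$ becomes the character of $SL_3$ with highest weight $(\mu_1-\mu_2,\mu_2-\mu_3)$. These characters are linearly independent, and the weight determines $\mu$ because $|\mu|$ is fixed. So Lemmas \ref{values} and \ref{three} prove case (i).

In case (ii), a product $s_{\lambda^1}\cdots s_{\lambda^s}$ contains $s_\mu$ only if every $\lambda^i$ is contained in $\mu$. By (\ref{product}) and the classical Littlewood-Richardson rule \cite{fu}, it is therefore enough to find the coefficient of $s_\lambda$ in $F_D$ when $\lambda_3\leq1$ and $D$ is connected, with $n$ rows and $k$ columns. If $n=1$, then (\ref{step}) parametrizes $\PP^k$ birationally, and $F_D=s_{(k)}$.

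Let $n\geq2$. By Lemmas \ref{values} and \ref{hook}, $F_D(y_1,y_2|z)$ vanishes at $z=-y_2$. So does (\ref{BR}), whereas $s_{(d)}(y_1,y_2|{-y_2})=y_1^d$. Hence $F_D$ has no term with one row. Dividing by $(y_1+z)(y_2+z)(y_1y_2)^{k-1}z^{n-2}$ turns (\ref{BR}) into
$$
\tau^{n-2-b}\,s_{(k-\lambda_2,k-\lambda_1)}(t_1,t_2),
$$
and these Laurent polynomials are linearly independent. The coefficient of $s_\beta$ in $\prod h_{\alpha_i}$ is the number of semistandard tableaux of shape $\beta$ and content $\alpha$, so Lemma \ref{values} proves case (ii). Case (iii) follows from (\ref{dual}), and Theorem \ref{lr} is proved.

\medskip

We add two statements about larger shapes. Write $w\to w'$ if $w'$ is obtained from $w$ by $n$ successive exchanges of entries in positions $a_i\leq n<b_i$, where the $a_i$ are distinct and each exchange raises the length by one. Pieri's formula \cite{so} says that $x_1\cdots x_n\Sch_w=\sum_{w\to w'}\Sch_{w'}$.

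\begin{corollary}\label{four}
Let $\mu=(\lambda_1+m,\dots,\lambda_n+m)$ be a partition of $\ell(u)-\ell(w)$, where $m\geq0$ and the partition $\lambda$ does not contain $(4,3,2,1)$. Then $c^u_{w,\mu}$ counts the chains $w=w^0\to\dots\to w^m$ together with a reduction of $(w^m,u)$ of shape $\lambda$. For $n\leq4$ this covers every $w$ and every Schur polynomial in $n$ variables.
\end{corollary}

\begin{proof}
In $n$ variables $s_\mu=(x_1\cdots x_n)^ms_\lambda$. For $n\leq4$ take $m=\mu_n$.
\end{proof}

The puzzle rules of \cite[Theorems 1 and 2]{kz} compute $\Sch_\pi\Sch_\rho$ whenever at most two positions from the first descent of $\pi$ to the last descent of $\rho$, inclusive, are descents of $\pi$ or $\rho$. So they compute $c^u_{w,\mu}$ if $w$ has at most one descent after position $n$.

\begin{proposition}\label{tail}
Suppose that $w(n+1),\dots,w(N)$ has no decreasing subsequence of length three. Let $w\sigma$ be obtained by moving the left-to-right maxima of this sequence, in order, to its front. Then for every $\mu$ the coefficient $c^u_{w,\mu}$ is zero unless $\ell(u\sigma)=\ell(u)+\ell(\sigma)$. In that case it equals $c^{u\sigma}_{w\sigma,\mu}$, which is counted by the puzzles of \cite{kz}.
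\end{proposition}

\begin{proof}
The remaining entries increase, so $w\sigma$ has at most one descent after position $n$. We pass from $w$ to $w\sigma$ by $\ell(\sigma)$ exchanges of adjacent entries, each at an ascent. Apply (\ref{cycle}) at every step.
\end{proof}

\section{Technical details in the proof of Theorem \ref{lr}.}

\begin{proof}[Proof of Lemma \ref{values}]
Summing the residues of $\xi^{\pm j}/\prod_c(\xi-t_c)$ gives, for $j\geq0$,
\begin{equation}\label{res}
\int_A\xi_A^j=h_{j-2}(t_0,t_1,t_2),\qquad\int_A\xi_A^{-j}=y_0y_1y_2\,h_{j-1}(y_0,y_1,y_2),
\end{equation}
where $h_i=0$ for $i<0$. By Lemma \ref{key} it suffices to follow the value of a graph through each move, and to evaluate the terminal graphs.

Write $[pL]=\xi_L-\xi_p$. By (\ref{res}), the integral over an unmarked vertex is $0$ if its degree is at most one, and $1$ if its degree is two. This accounts for Move 1 and for the preliminary step of Move 5.

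Let $\delta_{AB}$ be $\prod_{c'\neq c}(t_c-t_{c'})$ if $\xi_A=\xi_B=t_c$, and zero if $\xi_A\neq\xi_B$. Inserting this factor in the integral amounts to merging $A$ and $B$. For Move 2 we need the identity
$$
[pL][qL][pM][qM]=\delta_{pq}[pL][pM]+\delta_{LM}[pL][qL]
$$
for all values of the variables in $\{t_0,t_1,t_2\}$. Both sides vanish if a point and a line have the same value. Otherwise we may assume by symmetry that $\xi_p=\xi_q=t_0$ and $\xi_L=t_1$. Put $f=t_1-t_0$ and $g=t_2-t_0$. The identity reads $f^2g^2=fg\cdot fg$ if $\xi_M=t_2$, and $f^4=fg\cdot f^2+f(f-g)\cdot f^2$ if $\xi_M=t_1$.

These computations also cover Moves $1^*$ and $4^*$. Move $2^*$ is the identity $[OL]=\xi_L+\tau$, and Move $3^*$ is the identity $\int_L[OL]\,\xi_L^m=h_{m-1}(t_1,t_2)$. The graph $O$ has value $1$, so the second statement is proved.

Now let $t_0t_1t_2=1$. Moves 3, 4 and 5 are the identities
$$
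\frac{\xi_L}{\xi_p}=1+\frac{[pL]}{\xi_p},\qquad\qquad \xi_L\xi_M=\int_p\frac{[pL][pM]}{\xi_p},
$$
$$
\frac{[pL][qL]}{\xi_p\xi_q}=[pL][qL]\,\xi_L+\delta_{pq}[pL]\,\frac{\xi_L}{\xi_p}.
$$
The first is clear, and the second follows from (\ref{res}). In the third, all terms vanish if $\xi_L\in\{\xi_p,\xi_q\}$. If the three values are distinct, it follows from $\xi_p\xi_q\xi_L=1$. If $\xi_p=\xi_q=t_0$ and $\xi_L=t_1$, it reduces to $t_0^{-2}=t_1+(t_2-t_0)t_1/t_0$, which is true.

By (\ref{res}), the four kinds of terminal graphs have the values
$$
1,\qquad h_{a-1}(y),\qquad h_{b-2}(t),\qquad h_{a-1}(y)h_{b-1}(t)-h_{a-2}(y)h_{b-2}(t).
$$
Since $h_j(t)=s_{(j,j)}(y)$, Pieri's rule identifies them with the Schur polynomials prescribed by their weights.
\end{proof}

The other two lemmas are proved by computing one equivariant class in two ways. Let $T=(\C^*)^3$ act on $\C^3$ with weights $t_0,t_1,t_2$. Let $U$ be a $T$-module with nonzero weights, and let $\phi\colon Y\to U$ be a proper equivariant map from an irreducible variety. Put
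$$
\vol Y=\phi_*[Y]/\mathrm{eu}(U),
$$
where $\mathrm{eu}$ is the equivariant Euler class. This depends only on the image of $\phi$ and the degree of $\phi$ onto it. So it is unchanged by birational equivalences which commute with the maps to $U$. We use two cases of the localization theorem \cite{eg}, \cite[Section 4]{bri}.
\begin{itemize}
\item[(L1)] If $Y$ is an equivariant subbundle $\mathcal E\subset X\times U$, where $X$ is projective with trivial action, then $\vol Y=\int_X1/\mathrm{eu}(\mathcal E)$.
\item[(L2)] Let $Y$ be the zero scheme of an invariant section of a bundle $\mathcal F$ on a smooth variety $W$ with finitely many fixed points. If $Y$ is generically reduced and has the expected dimension, then $\vol Y=\sum_{P\in W^T}\mathrm{eu}(\mathcal F_P)/\mathrm{eu}(T_PW)$.
\end{itemize}
For a fixed point $p\subset\C^3$ of $\PP^2$ let $\xi_p$ be its weight, and for a fixed line $L\subset\C^3$ let $\xi_L$ be the weight of $\C^3/L$. In both $\PP^2$ and its dual, the tangent Euler class at the fixed point with $\xi=t_c$ is $\prod_{c'\neq c}(t_c-t_{c'})$. An incidence is the vanishing of a section of $\operatorname{Hom}(p,\C^3/L)$, which has weight $\xi_L-\xi_p$.

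\begin{proof}[Proof of Lemma \ref{three}]
{\it Constructibility.} When a dot is read, the point $p$ of its row has degree at most one. It differs from $q$, which belongs to an earlier row. Suppose a new line $L$ is created. If $p$ is attached to a line $L_0$, then $L_0,p,L,q$ is an ear added to the previous graph with $p$ deleted. If $p$ is isolated, we can add first $L$ and then $p$ as vertices of degree one. The point $p'$ is always added with degree one. So all graphs in the construction are constructible, and in particular tight.

{\it Planarity.} We maintain a drawing in a disc with terminals $1,\dots,N$ in order on the boundary. Every wire which sits at a point has a curve from that point to the terminal of its position, and there are no crossings.

At an empty box one of the two wires is fresh. It has no curve, or its curve ends at an isolated point where nothing else sits. So the two terminals can be exchanged. At a dot with a fresh column we double the curve of the row.

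At any other dot, the curves from $p$ and $q$ end at terminals $i$ and $i+1$. We keep the first, which now serves the column. If $L$ is new, we place it near these terminals and draw its edges along the two curves. We then join $L$ to terminal $i+1$ through $p'$. If $L$ is old, the two curves and the path $p,L,q$ cut off a region with no other terminal. Since $\deg p=1$, no edge or curve leaves $p$ into this region. So we can draw a path from $L$ through $p'$ to terminal $i+1$ inside it, following the edge $Lp$ and the curve of $p$. In both cases the curve from $q$ is erased. At the end we collapse the boundary to $\infty$, and $\Gamma(D)$ is admissible.

{\it The formula.} Run (\ref{step}) with vectors of $\C^3$ in place of numbers, and let $U=\C^N\otimes\C^3$. At each stage let $E$ be the variety of configurations of the current graph, together with a vector in $p\subset\C^3$ for each wire sitting at a point $p$. Fresh columns have the zero vector. Then $E$ is a vector bundle over $Z(\Gamma)$, irreducible by Lemma \ref{constr}, and it maps properly to $U$.

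At the start $E$ is birational to the space $(\C^3)^n$ of initial vectors. If $E'$ is the variety after a dot, then (\ref{step}) defines a birational map from $E\times\C$ to $E'$. For a fresh column it is $(r,\theta)\mapsto(\theta r,r)$. Otherwise $p\neq q$ in a general configuration, so $L=p\oplus q$, and we let $p'$ be spanned by $r'$. Conversely $r=c'$, and we recover $c$ and $\theta$ by decomposing $r'$ in $p\oplus q$.

Hence the final $E$ is birational over $U$ to $(\C^3)^n\times\C^d$, and so to the bundle $V\otimes\C^3$ on $X$. By (L1) and (\ref{F}),
$$
\vol E=\int_X\prod_{i=1}^n\prod_{c=0}^2\frac1{t_c-x_i}=(y_0y_1y_2)^nF_D(y_0,y_1,y_2).
$$
On the other hand, $E$ is cut out by the incidence equations in a sum of tautological line bundles, one for each mark, over a product of projective planes. By Lemma \ref{constr} and (L2), $\vol E=\langle\Gamma(D)\rangle$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hook}]
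Let $G$ be the graph at some stage of the construction, before the corners are merged. Each step adds vertices of degree one or the ear $L,p',M,q$, so $G$ is constructible. Since $\Gamma^*(D)-O$ is obtained from the final $G$ by deleting vertices, it is tight.

{\it Planarity.} We maintain a drawing of $G$ in a disc in which every term of the polygon, point or line, counted with repetitions, has a curve to the boundary. The curves arrive in the order of the polygon and create no crossings. If the row of a dot is fresh, we first triple the curve of $p$ and put $L$ on the middle copy. In all cases we then erase the curves between those of $L$ and $q$. If $M=L$, we triple the curve of $L$ and put $p'$ on the middle copy. Otherwise we draw the path $L,p',M,q$ along the curves of $L$ and $q$, with $p'$ and $M$ next to the boundary. At the end we collapse the boundary and the curves of the corners to $O$. Thus $\Gamma^*(D)$ is planar.

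{\it A birational model.} Give every wire a vector $\zeta\in\C^2$, with weights $t_1,t_2$, and a scalar $\eta$ of weight $\tau$. Let $U$ be the space of all such data. Initially rows have arbitrary $\zeta$ and $\eta=0$, while columns have $\zeta=0$ and arbitrary $\eta$. At a dot we change the data of the row and the column by (\ref{step}) and its inverse transpose:
\begin{equation}\label{step2}
(\zeta'_r,\eta'_r)=(\zeta_c+\theta\zeta_r,\ \eta_c),\qquad(\zeta'_c,\eta'_c)=(\zeta_r,\ \eta_r-\theta\eta_c).
\end{equation}
This preserves $\eta_r\zeta_r+\eta_c\zeta_c$. The initial data and the parameters of the dots form a variety birational over $U$ to the bundle $(V\otimes\C^2)\oplus V^\perp$ on $X$. Since $\mathrm{eu}(V^\perp)=\tau^N/\prod_i(\tau+x_i)$, its volume by (L1) is
\begin{equation}\label{vol1}
(y_1y_2)^nz^kF_D(y_1,y_2|z).
\end{equation}

Identify $\C^2$ with the chart $[1:*:*]$ of $\PP^2$, whose weights are $t_1+\tau$ and $t_2+\tau$. At each stage let $E$ parametrize the following objects:
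\begin{itemize}
\item a configuration of $G$ with $o$ at the origin and all corners in the chart;
\item for each side $(p,L,p')$, a vector $\zeta$ parallel to $L$ and a scalar $\eta$ with $p'-p=\eta\zeta$;
\item initial data for the fresh wires.
\end{itemize}
The corners are determined by the $\zeta$ and $\eta$, so $E$ is closed in the product of $U$ with projective planes, and it maps properly to $U$. Translations identify the part of $Z(G)$ where $o$ is in the chart with the product of $\C^2$ and the part where $o$ is the origin. So, by Lemma \ref{constr}, the latter is irreducible, generically reduced and of the expected dimension. Its general member is faithful and has all points in the chart. Each side adds two coordinates and one equation. The solutions always form a curve, which is smooth and irreducible when $p'\neq p$. As in Lemma \ref{constr}, it follows that $E$ is irreducible, generically reduced and of the expected dimension.

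Let $E'$ be the variety after a dot. Formula (\ref{step2}) gives a rational map from $E\times\C$ to $E'$. Here $L$ is the line through $p$ with direction $\zeta_r$, the new point is $p'=p+\eta'_c\zeta'_c$, and $M$ is the line through $q$ with direction $\zeta'_r$. If $q$ is adjacent to $L$, then $q-p=\eta_r\zeta_r+\eta_c\zeta_c$ shows that $\zeta_c$ is parallel to $L$, so that $M=L$ as required.

This map is birational. Indeed, the old middle corner $\bar p=p_i$ is still a vertex of $G$ and lies on $L$. From a general point of $E'$ we read off $\zeta_r=\zeta'_c$ and $\eta_c=\eta'_r$, both nonzero. We find $\eta_r$ from $\bar p-p=\eta_r\zeta_r$, and then $\theta$ and $\zeta_c$ from (\ref{step2}). These values satisfy $q-\bar p=\eta_c\zeta_c$. So $\zeta_c$ is parallel to the old line of the column, or is zero if the column was fresh, and $\eta_r=0$ if the row was fresh. This gives the inverse map. Hence the volume of the final $E$ is (\ref{vol1}).

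{\it The corners.} At every stage, if the polygon visits a corner twice, the wires of the sides between the visits form a union of components for the dots read so far. This follows by induction: since $p'$ is new, such a part of the polygon contains both new sides or neither. As $D$ is connected, the final polygon has $N$ sides and $N$ distinct corners.

Its sides do not all have the same line. Otherwise all the vectors $\zeta$ would be parallel, so two general vectors of $V$ would be proportional, contrary to $n\geq2$. A line which carries $m\geq1$ sides is therefore adjacent to at least $m+1$ corners, and it remains adjacent to $O$ after $m$ edges are erased. So $\Gamma^*(D)$ is an admissible anchored graph.

{\it The formula.} We apply (L2) to the final $E$. Take the product of a chart for each corner other than $o$ and a projective plane for each vertex which is not a corner. For lines which carry sides, omit the line at infinity. Let $W$ be the bundle over this product with coordinates $(\zeta,\eta)$ for each side, with $\zeta$ parallel to its line.

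Put $K=(t_1+\tau)(t_2+\tau)$. At a fixed point of $W$ all corners are at the origin, and their charts contribute $K^{1-N}$. For a side with line $L$, the direction of $L$ has weight $t'$, where $\{t',\xi_L\}=\{t_1,t_2\}$. The coordinates and the equation of this side contribute
$$
\frac{t'+\tau}{t'\tau}=\frac{K}{t_1t_2\tau}\cdot\frac{\xi_L}{\xi_L-t_0}.
$$
The last fraction adds a mark to $L$ and erases one of its edges to $O$. The omitted value $\xi_L=t_0$ contributes nothing to $\langle\Gamma^*(D)\rangle^*$, because $L$ is still adjacent to $O$. Therefore
$$
\vol E=K\,(y_1y_2z)^N\langle\Gamma^*(D)\rangle^*.
$$
Since $K=(y_1+z)(y_2+z)/(y_1y_2z^2)$, comparison with (\ref{vol1}) proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{agpr} N. Affolter, M. Glick, P. Pylyavskyy, S. Ramassamy. \emph{Vector-relation configurations and plabic graphs.} Selecta Math. 30 (2024).

\bibitem{ab} N. Arkani-Hamed, J. Bourjaily, F. Cachazo, A. Goncharov, A. Postnikov, J. Trnka. \emph{Grassmannian geometry of scattering amplitudes.} Cambridge University Press, 2016.

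\bibitem{br} A. Berele, A. Regev. \emph{Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras.} Adv. Math. 64 (1987), 118--175.

\bibitem{bs1} N. Bergeron, F. Sottile. \emph{Schubert polynomials, the Bruhat order, and the geometry of flag manifolds.} Duke Math. J. 95 (1998), 373--423.

\bibitem{bs2} N. Bergeron, F. Sottile. \emph{Skew Schubert functions and the Pieri formula for flag manifolds.} Trans. Amer. Math. Soc. 354 (2002), 651--673.

\bibitem{bri} M. Brion. \emph{Equivariant Chow groups for torus actions.} Transform. Groups 2 (1997), 225--267.

\bibitem{eg} D. Edidin, W. Graham. \emph{Localization in equivariant intersection theory and the Bott residue formula.} Amer. J. Math. 120 (1998), 619--636.

\bibitem{fkk} B. Fontaine, J. Kamnitzer, G. Kuperberg. \emph{Buildings, spiders, and geometric Satake.} Compos. Math. 149 (2013), 1871--1912.

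\bibitem{fu} W. Fulton. \emph{Young tableaux.} Cambridge University Press, 1997.

\bibitem{hu} D. Huang. \emph{Schubert products for permutations with separated descents.} Int. Math. Res. Not. (2023).

\bibitem{ks} R. Kenyon, S. Sheffield. \emph{Dimers, tilings and trees.} J. Combin. Theory Ser. B 92 (2004), 295--317.

\bibitem{kn} A. Knutson. \emph{Descent-cycling in Schubert calculus.} Experiment. Math. 10 (2001), 345--353.

\bibitem{kls} A. Knutson, T. Lam, D. Speyer. \emph{Positroid varieties: juggling and geometry.} Compos. Math. 149 (2013), 1710--1752.

\bibitem{ky} A. Knutson, A. Yong. \emph{A formula for K-theory truncation Schubert calculus.} Int. Math. Res. Not. (2004), 3741--3756.

\bibitem{kz} A. Knutson, P. Zinn-Justin. \emph{Schubert puzzles and integrability III: separated descents.} arXiv:2306.13855.

\bibitem{ko} M. Kogan. \emph{RC-graphs and a generalized Littlewood-Richardson rule.} Int. Math. Res. Not. (2001), 765--782.

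\bibitem{ko2} M. Kogan. \emph{Generalization of Schensted insertion algorithm to the cases of hooks and semi-shuffles.} J. Combin. Theory Ser. A 102 (2003), 110--135.

\bibitem{ku} G. Kuperberg. \emph{Spiders for rank 2 Lie algebras.} Comm. Math. Phys. 180 (1996), 109--151.

\bibitem{ls} A. Lascoux, M.-P. Sch\"utzenberger. \emph{Polyn\^omes de Schubert.} C. R. Acad. Sci. Paris 294 (1982), 447--450.

\bibitem{le} C. Lenart. \emph{Growth diagrams for the Schubert multiplication.} J. Combin. Theory Ser. A 117 (2010), 842--856.

\bibitem{mr} R. Marsh, K. Rietsch. \emph{Parametrizations of flag varieties.} Represent. Theory 8 (2004), 212--242.

\bibitem{mpp} K. M\'esz\'aros, G. Panova, A. Postnikov. \emph{Schur times Schubert via the Fomin-Kirillov algebra.} Electron. J. Combin. 21 (2014), arXiv:1210.1295.

\bibitem{po} A. Postnikov. \emph{Total positivity, Grassmannians, and networks.} arXiv:math/0609764.

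\bibitem{sa} M. Samuel. \emph{Dominant permutations, positive mixed-variable formulas, and product-splitting equivalence for (double) Schubert polynomials.} arXiv:2611.10953.

\bibitem{so} F. Sottile. \emph{Pieri's formula for flag manifolds and Schubert polynomials.} Ann. Inst. Fourier 46 (1996), 89--110.

\bibitem{va} R. Vakil. \emph{A geometric Littlewood-Richardson rule.} Ann. of Math. 164 (2006), 371--421.

\bibitem{yu} T. Yu. \emph{Two-row Schur times Schubert via parallel classes of positroid varieties.} arXiv:2611.07351.

\end{thebibliography}
\end{document}
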